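# Biautomaticity Refuted – For Thompson's Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that none of Thompson's groups $F$, $T$ and $V$ is biautomatic, and that $T$ and $V$ are not even semihyperbolic. Every bicombing of $T$ has length function $\Omega(n\log n)$, and every bicombing of $V$ has length function $\Omega(n\log n/\log\log\log n)$.

We read a word in the generators as an algorithm that restructures a binary tree near its root. A bicombing must keep every short symmetry of its target short at all intermediate times, and this handicaps it much like an online algorithm. For $V$, we adapt the online/offline separation for unordered trees of Fredman and of Munro, Peng, Wild and Zhang. A geodesic can apply one hard permutation to many blocks at once by transposing them, whereas a bicombing must keep the blocks apart and pay for each. For $T$, the same handicap forces interleaved accesses, to which Wilber's bound applies. For $F$, we combine it with a pumping argument.

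## 1 Introduction

A long-standing question about Thompson's groups $F<T<V$ is whether they have the algorithmic structure typical of nonpositive curvature. Guba and Sapir [14] asked whether $F$ is automatic. The question arises equally for $T$ and $V$, and for the two-sided version of automaticity:

> *Is any of Thompson's groups biautomatic, or at least semihyperbolic?*

Biautomatic groups are semihyperbolic. Semihyperbolic groups are of type $FP_\infty$, have at most quadratic Dehn function, and have solvable conjugacy problem [1]. None of these tests has excluded a Thompson group. All three are of type $F_\infty$ [5] and have solvable conjugacy problem [3]. The Dehn functions of $F$ and $T$ are quadratic [13, 19]. That of $V$ is conjectured to be quadratic, with a sextic upper bound currently known [18, 22].

In this paper, we show that all three groups fail to be biautomatic, and that $T$ and $V$ fail to be semihyperbolic. To our knowledge, none of these five cases was decided before. One-sided automaticity, and semihyperbolicity of $F$, are not decided here.

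Let $G$ be a group with a finite symmetric generating set $S\ni 1$. We write $\|g\|$ for word length and put $d(g,h)=\|g^{-1}h\|$. A word $w$ over $S$ represents $\bar w\in G$. Its prefix of length $t$ represents $\bar w(t)$, with $\bar w(t)=\bar w$ once $t\ge|w|$.

**Definition 1.1 (Bicombing).** A *bicombing* with constant $K$ is a set $\mathcal L$ of words over $S$ that represents every element of $G$ and satisfies
$$d\big(a\,\bar w(t),\,\bar w'(t)\big)\le K\qquad\text{for all }t,$$
whenever $w,w'\in\mathcal L$ and $\bar w'=a\bar w b$ with $a,b\in S$. Its *length function* $\Lambda(n)$ is the least $L$ such that every $g$ with $\|g\|\le n$ is represented in $\mathcal L$ by a word of length at most $L$.

A group is *biautomatic* if, for some $S$, it has a bicombing that is a regular language [10, 12]. It is *semihyperbolic* if, for some $S$, it has a bicombing by uniform quasi-geodesics [1]. In that case $\Lambda(n)=O(n)$.

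**Theorem 1.2 (Bicombing/Geodesic Separation).** *For every finite generating set,*

1. *every bicombing of $V$ has $\Lambda(n)=\Omega(n\log n/\log\log\log n)$, and*
2. *every bicombing of $T$ has $\Lambda(n)=\Omega(n\log n)$.*

*In particular, neither $T$ nor $V$ is semihyperbolic.*

The proofs use torsion elements, which $F$ lacks. Under the additional assumption that the bicombing is regular, we can treat $F$ as well.

**Theorem 1.3 (No Biautomatic Structure).** *No finitely generated group $G$ with $F\le G\le V$ is biautomatic. In particular, $F$, $T$ and $V$ are not biautomatic.*

Our starting point is the separation of online and offline algorithms for unordered binary trees, due to Fredman [11] and extended to tournament heaps by Munro, Peng, Wild and Zhang [20]. A counting argument shows that some permutation $\pi$ of $b$ leaves costs $\Omega(b\log b)$ local moves. An algorithm that knows it must apply $\pi$ to many blocks can nevertheless transpose them, apply $\pi$ once, and transpose back. An online algorithm lacks this knowledge.

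A bicombing does know its target, but transposing is still out of its reach. Exchanging two blocks is a short symmetry of the target, and it would become long while the blocks are interleaved. This gives part 1 of Theorem 1.2. The other results apply the same restriction to other targets.

**Outline.** Section 2 describes Thompson's groups as tree algorithms and reviews earlier work. Section 3 proves Theorem 1.2, and Section 4 proves Theorem 1.3. Section 5 lists what remains open.

## 2 Background

We write $\lg$ for the binary logarithm. Constants hidden in $O$ and $\Omega$ may depend on $S$ and $K$. Maps are composed from right to left.

### 2.1 Thompson's Groups as Tree Algorithms

Let $\mathcal C=\{0,1\}^\omega$. The *cone* $[u]$ of a finite binary word $u$ consists of the sequences that begin with $u$. Any two cones are nested or disjoint.

A homeomorphism $g$ of $\mathcal C$ is *rigid on* $u$ if there is a word $v$ with $g(u\xi)=v\xi$ for all $\xi\in\mathcal C$. We then write $g(u)=v$. The group $V$ consists of the homeomorphisms that are rigid on all but finitely many words. Its subgroups $F$ and $T$ preserve the lexicographic order and the associated cyclic order, respectively [7].

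Let $N(g)$ be the set of words on which $g$ is not rigid, and let $c(g)=|N(g)|$. This set is closed under prefixes, so it is the set of internal nodes of a binary tree. We call the $c(g)+1$ leaves of that tree the *leaves of $g$*. They are mapped bijectively to the leaves of $g^{-1}$, so $c(g^{-1})=c(g)$.

A composition of rigid maps is rigid, and hence
$$u\in N(hg)\setminus N(g)\quad\Longrightarrow\quad g(u)\in N(h).\tag{1}$$
It follows that $|N(hg)\setminus N(g)|\le c(h)$ and $|N(hg)\,\triangle\,N(g)|\le 2c(h)$.

Given a finite symmetric $S\subset V$, we fix $r\ge1$ such that all leaves of all $s\in S$ have length at most $r$. A generator thus replaces a prefix of length at most $r$ by a word of length at most $r$. Moreover, $c(s)<2^r$, and so
$$c(g)\le 2^r\|g\|.\tag{2}$$
We use two published bounds in the other direction:
$$\|g\|=O\big(c(g)\log(c(g)+2)\big)\ \text{ in }V\ \ [4],\qquad\qquad \|g\|=O(c(g))\ \text{ in }T\ \ [6].\tag{3}$$

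For $h\in V$, let $h_{[u]}$ map $u\xi$ to $u\,h(\xi)$ and fix everything outside $[u]$. If $h\in F$, then $h_{[u]}\in F$. If $g$ is rigid on $u$, then
$$g\,h_{[u]}\,g^{-1}=h_{[g(u)]}.\tag{4}$$

An *execution for $g$* of length $L$ is a sequence $1=q_0,q_1,\dots,q_L=g$ with $q_tq_{t-1}^{-1}\in S$. One should think of $q_t(\xi)$ as the address of the item $\xi$ at time $t$. Each step rearranges subtrees near the root. A word $w$ representing $g^{-1}$ gives the execution $q_t=\bar w(t)^{-1}$ for $g$. If $w\in\mathcal L$, we call it an *$\mathcal L$-execution*.

### 2.2 Normal Forms for Thompson's Groups

The closest negative results we know concern $F$ with its standard generators. Cleary, Elder and Taback [8] showed that it has no regular language of geodesics. Hauze [15] excluded automatic structures whose words are within an additive constant of geodesic length. Our theorems allow any generating set and do not assume near-geodesic words, but they use fellow travelling on both sides.

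### 2.3 Ordered and Unordered Binary Trees

Wilber [23] bounded the cost of an access sequence in a binary search tree from below by counting alternations between the two halves of dyadic intervals. Lemma 3.5 is a circular version of this bound, with a proof modelled on that of Demaine, Harmon, Iacono and Pătraşcu [9].

For unordered trees, transposition defeats Wilber's bound, and lower bounds come from counting short executions [11, 20, 21]. Lemma 3.2 is the transposition step of [11, 20], written in $V$. A similar saving was used earlier by Li, Tromp and Zhang [17] for nearest-neighbour interchanges.

### 2.4 Further Related Work

Lemma 3.1 is the standard observation behind the theory of centralizers in biautomatic and semihyperbolic groups [1, 12]. We use it with its linear dependence on the length of the commuting element. Lehnert and Schweitzer [16] exploited the fact that a word over $V$ acts on a single address like a pushdown automaton. Section 4 combines this viewpoint with context-free pumping [2].

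## 3 Bicombing and Geodesic Separations

We first isolate the restriction that all bicombings obey. We then show that it is expensive for unordered trees and for cyclically ordered ones.

### 3.1 Symmetries Stay Short

**Lemma 3.1 (Conjugation bound).** *Let $\mathcal L$ be a bicombing of $G$ with constant $K$, and let $(q_t)$ be an $\mathcal L$-execution for $g$. For all $\sigma\in G$ and all $t$,*
$$\|q_t\sigma q_t^{-1}\|\le K\big(\|\sigma\|+\|g\sigma g^{-1}\|\big).$$
*In particular, $\|q_t\sigma q_t^{-1}\|\le 2K\|\sigma\|$ if $\sigma$ commutes with $g$.*

*Proof.* Assume $\sigma\ne1$. Let $w\in\mathcal L$ be the underlying word, and put $\sigma'=g\sigma g^{-1}$. Since $\bar w=g^{-1}$, we have $\bar w=\sigma\bar w\sigma'^{-1}$.

Pass from $\bar w$ to $\sigma\bar w\sigma'^{-1}$ by $\|\sigma\|+\|\sigma'\|$ one-letter multiplications on the left or right. Choose a word of $\mathcal L$ for each element on the way, using $w$ itself at both ends. Definition 1.1, left-invariance of $d$ and the triangle inequality give
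$$d(\sigma\bar w(t),\bar w(t))\le K(\|\sigma\|+\|\sigma'\|).$$
The left side equals $\|q_t\sigma q_t^{-1}\|$. ∎

### 3.2 Unordered Trees

In this subsection, $G=V$. For $b\ge2$, let $z_j=1^{j-1}0$ for $j<b$, and let $z_b=1^{b-1}$. A permutation $\pi$ of $\{1,\dots,b\}$ defines the element $\hat\pi\colon z_j\xi\mapsto z_{\pi(j)}\xi$ of $V$.

We call the $2^k$ cones $[i]$ with $i\in\{0,1\}^k$ *blocks*. Our target applies $\pi$ inside every block:
$$g_{\pi,k}(i\,z_j\,\xi)=i\,z_{\pi(j)}\,\xi .$$
An unrestricted execution pays for $\pi$ only once.

**Lemma 3.2 (Transposition).** *If $2^k\le b$, then $\|g_{\pi,k}\|=O(2^kb+b\log b)$.*

*Proof.* Let $\theta_k\in V$ map $i\,z_j\,\xi$ to $z_j\,i\,\xi$ for all $i\in\{0,1\}^k$ and all $j$. Then $g_{\pi,k}=\theta_k^{-1}\hat\pi\,\theta_k$, and $\|\hat\pi\|=O(b\log b)$ by (3). It remains to show that $\|\theta_k\|=O(2^kb)$.

*Two blocks.* Let $x\in V$ exchange the first two letters of a sequence. The element $\theta_1$ moves the first letter past $z_j$, one letter at a time, so
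$$\theta_1=x_{[1^{b-2}]}\cdots x_{[11]}\,x_{[1]}\,x .$$
Let $y\in V$ be given by $00\mapsto0$, $01\mapsto10$, $1\mapsto11$. By (4), $x_{[1^j]}=y^{j-1}x_{[1]}y^{-(j-1)}$ for $j\ge1$. The product therefore telescopes to
$$\theta_1=y^{b-2}\big(y^{-1}x_{[1]}\big)^{b-2}x,$$
which gives $\|\theta_1\|=O(b)$.

*Working inside a cone.* The map $h\mapsto h_{[0]}$ is a homomorphism, so $\|h_{[0]}\|=O(\|h\|)$. For every nonempty word $u$ there is $\gamma\in V$ with $\gamma(0)=u$ and $c(\gamma)\le|u|$. By (3) and (4),
$$\|h_{[u]}\|=O\big(\|h\|+|u|\log(|u|+2)\big).$$

*Many blocks.* We have $\theta_k=\theta_1\,(\theta_{k-1})_{[0]}\,(\theta_{k-1})_{[1]}$. Unrolling this recursion writes $\theta_k$ as a product of the $2^k-1$ elements $(\theta_1)_{[u]}$ with $|u|<k$. Each has length $O(b+k\log(k+2))=O(b)$. ∎

Call an execution *$M$-separated* if, at every time $t$, the image $q_t([i])$ of every block is a union of at most $M$ cones. Such an execution must pay for $\pi$ in each block.

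**Lemma 3.3 (Adversarial permutation).** *For all $b,M\ge2$ there is a permutation $\pi$ of $\{1,\dots,b\}$ such that, for every $k\ge1$, each $M$-separated execution for $g_{\pi,k}$ has length $\Omega(2^k\,b\log b/\log M)$.*

*Proof.* We record the contents of each block while forgetting where its parts are located.

Fix a block $[i]$. The set $q_t([i])$ is partitioned by its maximal cones, and there are at most $M$ of them. The *piece* belonging to a maximal cone $[u]$ is the map $e\colon\mathcal C\to\mathcal C$ defined by
$$q_t^{-1}(u\xi)=i\,e(\xi).$$
Let $P_t(i)$ be the set of these pieces. Then $P_0(i)=\{\mathrm{id}\}$ and $P_L(i)=\{\hat\pi^{-1}\}$.

Consider a step $q_t=s\,q_{t-1}$, and put $X=q_{t-1}([i])$. Let $X_0$ be the union of those leaf cones of $s$ that are contained in $X$. A maximal cone of $X$ is of one of two kinds.

- It is *large* if it is a union of leaf cones of $s$. Its word then has length at most $r$. The large cones are exactly the maximal cones of $X_0$.
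- Otherwise it is *small*. It is then properly contained in a leaf cone of $s$ that does not lie in $X$.

The same classification applies to $s(X)$, with $s^{-1}$ and $s(X_0)$ in place of $s$ and $X_0$. The generator $s$ maps the small cones of $X$ rigidly onto the small cones of $s(X)$, and their pieces do not change. This has two consequences.

*A step changes few blocks.* If $X_0=\emptyset$, then $P_t(i)=P_{t-1}(i)$. The images of distinct blocks are disjoint, and $s$ has at most $2^r$ leaves. So one step changes $P(i)$ for at most $2^r$ blocks.

*A change has a short description.* Suppose we know $P_{t-1}(i)$, the generator $s$, and the large cones of $X$ together with their pieces. Then we know $X_0$ and the restriction of $q_{t-1}^{-1}$ to $X_0$, apart from the constant prefix $i$. This determines the large cones of $s(X)$ and their pieces, and hence $P_t(i)$.

The large cones with their pieces form a partial function from the words of length at most $r$ to $P_{t-1}(i)$. So a given set of at most $M$ pieces has at most
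$$B=|S|\,(M+1)^{2^{r+1}}$$
possible successors. This collection of successors does not depend on $i$ or $k$.

At most $(B+1)^\mu$ sets can therefore be reached from $\{\mathrm{id}\}$ by at most $\mu$ changes. The $b!$ sets $\{\hat\pi^{-1}\}$ are distinct, so some $\pi$ requires at least $\lg(b!)/\lg(B+1)$ changes. For this $\pi$, each of the $2^k$ blocks undergoes that many changes. We conclude that
$$L\ \ge\ 2^{k-r}\,\frac{\lg(b!)}{\lg(B+1)}\ =\ \Omega\!\left(\frac{2^k\,b\log b}{\log M}\right).\qquad∎$$

It remains to see that a bicombing cannot interleave the blocks.

**Lemma 3.4 (Blocks stay apart).** *Let $\mathcal L$ be a bicombing of $V$. There is a constant $A$ such that, for all $b$, $\pi$ and $k\ge2$, every $\mathcal L$-execution for $g_{\pi,k}$ is $Ak^2$-separated.*

*Proof.* For blocks $[i]\ne[i']$, let $\tau_{ii'}$ exchange them rigidly and fix everything else. It commutes with $g_{\pi,k}$. Since $c(\tau_{ii'})\le2k$, we have $\|\tau_{ii'}\|=O(k^2)$ by (3).

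Fix $t$, and put $\sigma_{ii'}=q_t\tau_{ii'}q_t^{-1}$. Lemma 3.1 and (2) give $c(\sigma_{ii'})=O(k^2)$. The set of points moved by $\sigma_{ii'}$ is $q_t([i]\cup[i'])$.

An involution cannot map a cone onto a proper subcone or a proper supercone. So on each of its leaf cones, $\sigma_{ii'}$ is either the identity or has no fixed point. Hence $q_t([i]\cup[i'])$ is a union of leaf cones of $\sigma_{ii'}$.

Choose a third block $[i'']$. Then
$$q_t([i])=q_t([i]\cup[i'])\cap q_t([i]\cup[i''])$$
is a union of leaf cones of the tree with internal nodes $N(\sigma_{ii'})\cup N(\sigma_{ii''})$. That tree has $O(k^2)$ leaves. ∎

### 3.3 Cyclically Ordered Trees

In this subsection, $G=T$. We let it act on the circle $\mathbb R/\mathbb Z$ in the usual way. A word $u$ corresponds to a standard dyadic interval $I_u$, whose midpoint we call $x_u$. If $g$ is rigid on $u$, it maps $I_u$ affinely onto $I_{g(u)}$.

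The *depth* of a dyadic point $x$ is the least $j\ge0$ with $2^jx\in\mathbb Z$. Thus $x_u$ has depth $|u|+1$. Every open arc $J$ contains a unique point $\operatorname{top}(J)$ of least depth, because any arc joining two distinct points of equal depth contains a point of smaller depth.

Fix an execution. A dyadic point $x$ is *shallow at time $t$* if $q_t(x)$ has depth at most $r$. Split the interior of $I_v$ into a left part $L_v$, which includes $x_v$, and a right part $R_v$. We call $v$ *active at time $t$* if both $L_v$ and $R_v$ contain a point that is shallow at time $t$.

**Lemma 3.5 (Wilber-style bound).**

1. *At any time, fewer than $2^{r+1}$ words are active.*
2. *If $L_v$ contains a shallow point at time $t'$ and $R_v$ contains one at time $t''$, then $v$ is active at some time between $t'$ and $t''$, inclusive.*

*Proof.* (1) There are $2^r$ shallow points. Those other than $0$ are the points $x_u$ for $u$ in some set $U$. If $v$ is active, then either $v\in U$, or $U$ contains extensions of both $v0$ and $v1$. Fewer than $|U|$ words have the latter property.

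(2) We first show the following claim. Let $J$ be an open arc and $s\in S$, and put $y=\operatorname{top}(J)$ and $y'=s^{-1}(\operatorname{top}(sJ))$. If $y\ne y'$, then both points have depth at most $r$.

Suppose that $J$ has no point of depth at most $r$. Then $J$ lies in the interior of some $I_z$ with $|z|=r$. There, $s$ shifts all depths by the same amount, so $y=y'$. Hence $y\neq y'$ implies that $y$ has depth at most $r$.

Now suppose that $y'$ has larger depth. Then $y'$ is interior to some $I_z$ with $|z|=r$, while $y$ is not. So $J$ contains an endpoint of $I_z$. The image of that endpoint is an endpoint of $I_{s(z)}$, and has smaller depth than $s(y')$. This contradicts the definition of $y'$, and proves the claim.

Let $y_t\in L_v\cup R_v$ be the point with $q_t(y_t)=\operatorname{top}(q_t(L_v\cup R_v))$. The point $y_{t'}$ is shallow at time $t'$, and $y_{t''}$ is shallow at time $t''$. So we are done if $y_{t'}\in R_v$ or $y_{t''}\in L_v$. Otherwise, there are consecutive times $t-1,t$ between $t'$ and $t''$ at which $y_{t-1}$ and $y_t$ lie in different parts. By the claim, both points are shallow at time $t-1$. ∎

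Let $\rho_j$ be the rotation by $2^{-j}$. Every power of $\rho_j$ is rigid on all words of length $j$, so its word length is $O(2^j)$ by (3). Symmetry under these rotations forces a bicombing to spread its work evenly at every scale.

**Lemma 3.6 (Forced interleaving).** *Let $\mathcal L$ be a bicombing of $T$. For all sufficiently large $k$, every $\mathcal L$-execution for $\rho_{k+1}$ has length $\Omega(k\,2^k)$.*

*Proof.* We measure progress by the set
$$E_t=N(q_t)\cap\{0,1\}^k .$$
It is empty at time $0$. At time $L$ it is all of $\{0,1\}^k$, since $\rho_{k+1}$ is rigid on no word of length $k$.

By (1), fewer than $2^r$ words enter $E_t$ in one step. If $u$ enters at step $t$, then $|q_{t-1}(u)|<r$, so $x_u$ is shallow at time $t-1$.

*Progress is almost symmetric.* Let $1\le j\le k$, and let $\rho$ be a power of $\rho_j$. It commutes with $\rho_{k+1}$. By Lemma 3.1 and (2), $\sigma=q_t\rho q_t^{-1}$ satisfies $c(\sigma)=O(2^j)$.

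We have $q_t\rho=\sigma q_t$ and $N(q_t\rho)\cap\{0,1\}^k=\rho^{-1}E_t$. By (1), there is an integer constant $K_1\ge2^r$ such that
$$|\rho E_t\,\triangle\,E_t|\le K_12^j\qquad\text{for all such }t,\ j\text{ and }\rho.\tag{5}$$

*Each time window reaches most intervals.* Fix $j\ge1$ such that $m=16K_12^j$ is at most $2^k$. For $0\le a\le\lfloor 2^k/m\rfloor$, let $t_a$ be the first time with $|E_t|\ge am$. Consider a window $[t_a,t_{a+1})$, and put $\Delta=E_{t_{a+1}}\setminus E_{t_a}$. Then $|\Delta|\ge m-2^r\ge m/2$, and (5) gives
$$|\rho\Delta\setminus\Delta|\le2K_12^j .$$

Let $\delta$ be the fraction of the words of length $j$ that are not a prefix of any word in $\Delta$. For a uniformly random power $\rho$ of $\rho_j$, the prefix of length $j$ of each $\rho(u)$ is uniformly distributed. Averaging over $\rho$ yields $\delta|\Delta|\le2K_12^j$, and so $\delta\le1/4$.

Consequently, at least $2^{j-2}$ words $v$ of length $j-1$ have extensions of both $v0$ and $v1$ in $\Delta$. For each $u\in\Delta$, the point $x_u$ is shallow at some time in the window. By Lemma 3.5(2), each such $v$ is active at some time in the window.

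*Summing up.* There are at least $2^k/(2m)$ disjoint windows. So the number of pairs $(v,t)$ with $|v|=j-1$, $t<L$ and $v$ active at time $t$ is at least
$$2^{j-2}\cdot\frac{2^k}{2m}=\frac{2^k}{128K_1}.$$
This holds for $k-O(1)$ values of $j$. By Lemma 3.5(1), the total number of active pairs is at most $2^{r+1}L$. Hence $L=\Omega(k2^k)$. ∎

### 3.4 Putting Things Together

*Proof of Theorem 1.2.* For $V$, take $b$ large and $k=\lfloor\lg\lg b\rfloor$. Let $\pi$ be the permutation of Lemma 3.3 for $M=\lceil Ak^2\rceil$. By Lemma 3.2, there is a constant $C$ with
$$\|g_{\pi,k}\|\le C\,b\lg b .$$
By Lemmas 3.3 and 3.4, every word of $\mathcal L$ representing $g_{\pi,k}^{-1}$ has length
$$\Omega\!\left(\frac{2^k\,b\log b}{\log k}\right)=\Omega\!\left(\frac{b\log^2b}{\log\log\log b}\right).$$
Given $n$, we choose the largest $b$ with $Cb\lg b\le n$. This proves part 1.

For $T$, we have $\|\rho_{k+1}\|\le C'2^k$ for a constant $C'$. We choose the largest $k$ with $C'2^k\le n$ and apply Lemma 3.6. This proves part 2. ∎

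## 4 Finite-State Executions

We now prove Theorem 1.3. Let $F\le G\le V$, and suppose that $\mathcal L$ is a bicombing of $G$ accepted by a deterministic finite automaton. Fix some $f\in F\setminus\{1\}$.

Lemma 3.1 limits how deeply an execution may bury a cone, in terms of the cone's initial and final depth. With an automaton, any sufficiently deep temporary burial can be repeated until it breaks this limit. We first make this precise. We then exhibit a target for which deep temporary burials are unavoidable.

**Lemma 4.1 (Bounded burial).** *There is a constant $H$ with the following property. Let $(q_t)$ be an $\mathcal L$-execution, and let $u$ be a word on which every $q_t$ is rigid. Put $\alpha_t=q_t(u)$, and assume that $|\alpha_t|\ge2r$ for all $t$. Then, for all $t_1\le t\le t_2$,*
$$|\alpha_t|\le\max\{|\alpha_{t_1}|,|\alpha_{t_2}|\}+H .$$

*Proof.* Let $H$ be the number of quadruples consisting of two states of the automaton and two binary words of length at most $2r$. Put $h_0=\max\{|\alpha_{t_1}|,|\alpha_{t_2}|\}$, and suppose that $|\alpha_t|>h_0+H$. Let $w\in\mathcal L$ be the word underlying the execution.

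*Finding a repetition.* For $h_0\le h\le h_0+H$, let $a(h)$ be the last time before $t$ at which the address has length at most $h$. Let $b(h)$ be the first such time after $t$.

A step changes the length by at most $r$. So throughout $[a(h),b(h)]$, the address has length greater than $h-r$. A step rewrites at most the first $r$ letters. So all addresses in this interval end in the same word $\gamma_h$ of length $h-2r$, and every step in the interval is rigid on the *front* that precedes $\gamma_h$.

The fronts at times $a(h)$ and $b(h)$ have length at most $2r$. Record these two fronts, together with the states of the automaton at those two times. Two levels $h<h'$ have the same record. Call its fronts $\beta$ and $\beta'$, and write $\gamma_{h'}=\eta\gamma_h$, where $\eta$ is nonempty.

Cut $w$ at the times $a(h)\le a(h')\le b(h')\le b(h)$ to obtain $w=w_1\,x\,w_2\,y\,w_3$. The parts of the execution corresponding to $x$, $w_2$ and $y$ act rigidly as
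$$\beta\mapsto\beta\eta,\qquad\beta\mapsto\beta',\qquad\beta'\eta\mapsto\beta',$$
respectively.

*Pumping.* The states agree, so $w_1x^nw_2y^nw_3\in\mathcal L$ for every $n\ge1$. Let $g_n$ be the target of its execution. The five parts move $u$ rigidly through
$$u\ \mapsto\ \beta\gamma_h\ \mapsto\ \beta\eta^n\gamma_h\ \mapsto\ \beta'\eta^n\gamma_h\ \mapsto\ \beta'\gamma_h\ \mapsto\ \alpha_L .$$
Put $\sigma=f_{[u]}\in F$. By (4), $g_n\sigma g_n^{-1}=f_{[\alpha_L]}$, which does not depend on $n$. Lemma 3.1, applied at the end of $w_1x^n$, gives
$$\big\|f_{[\beta\eta^n\gamma_h]}\big\|\le K\big(\|f_{[u]}\|+\|f_{[\alpha_L]}\|\big)\qquad\text{for all }n .$$
However, $f_{[v]}$ is not rigid on $v$, so $c(f_{[v]})\ge|v|$. By (2), the left side tends to infinity with $n$. This is a contradiction. ∎

*Proof of Theorem 1.3.* Take $n>2^{r+H}$ and $g=f_{[1^n]}$, and let $(q_t)$ be an $\mathcal L$-execution for $g$. For $0\le j<n$, put $u_j=1^j0$. The cones $[u_j]$ are disjoint, and $g$ is the identity on each of them.

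We show that each of these cones is near the root both before and after one common time $t^*$.

*Before $t^*$.* For $0\le j\le n$, let $a_j$ be the first time $t$ with $1^j\in N(q_t)$. These times exist because $1^n\in N(g)$. They satisfy $1\le a_j\le a_n$, because each $N(q_t)$ is closed under prefixes. Put $t^*=a_n-1$.

By (1), $q_{a_j-1}$ maps $1^j$ rigidly to a word of length less than $r$. So for $j<n$,
$$|q_{a_j-1}(u_j)|\le r,\qquad\text{and}\qquad a_j-1\le t^* .$$

*After $t^*$.* The map $q_{t^*}$ is rigid on $1^n$, while $g^{-1}$ acts nontrivially on $[1^n]$ and preserves it. So $q_{t^*}g^{-1}$ is not rigid on $1^n$, nor on any prefix $1^j$.

Let $b_j$ be the first time after $t^*$ at which $q_tg^{-1}$ is rigid on $1^j$. It exists because $q_Lg^{-1}=1$. Applying (1) to the inverse of step $b_j$ shows that $q_{b_j}g^{-1}$ maps $1^j$ to a word of length less than $r$. Since $g$ is the identity on $[u_j]$, we obtain
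$$|q_{b_j}(u_j)|\le r,\qquad\text{and}\qquad b_j>t^* .$$

*There is no room at time $t^*$.* Choose $m$ so large that, for all $j<n$ and $z\in\{0,1\}^m$, every $q_t$ is rigid on $u_jz$ with an image of length at least $2r$. At times $a_j-1$ and $b_j$, that image has length at most $r+m$. By Lemma 4.1,
$$|q_{t^*}(u_jz)|\le r+m+H .$$
Give each cone $[v]$ its uniform measure $2^{-|v|}$. Summing over $z$ shows that $q_{t^*}([u_j])$ has measure at least $2^{-r-H}$. These $n$ sets are disjoint, so $n\le2^{r+H}$. This contradicts the choice of $n$. ∎

## 5 Conclusion

We have treated bicombings of Thompson's groups as restricted tree algorithms, and ruled out biautomatic structures on all three groups. For $V$, the obstruction is the batching of a repeated permutation, which is also what separates offline from online tournament heaps. For $T$, it is Wilber's bound. For $F$, it is the inability of a finite automaton to limit how deeply a subtree is buried.

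All three arguments rest on Lemma 3.1, which needs fellow travelling under multiplication on both sides. They therefore leave open whether $F$, $T$ or $V$ is automatic.

Whether $F$ is semihyperbolic also remains open, since Section 3 needs torsion and Section 4 needs regularity. Finally, we do not know whether the factor $\log\log\log n$ in Theorem 1.2 can be removed.
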